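\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{note}{Notation}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Pn}{\mathcal P_n}
\newcommand{\cE}{\mathcal E}
\newcommand{\lm}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\Zin}{Z_{\mathrm{in}}}
\newcommand{\Zout}{Z_{\mathrm{out}}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Rigidity of Zeroes of Stationary GAFs]{Rigidity and Tolerance of the Zeroes of Stationary Gaussian Analytic Functions}
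\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask what the zeroes of a stationary Gaussian analytic function outside a bounded set reveal about the zeroes inside it. For entire functions we give the answer for every continuous spectral measure. The outside zeroes determine the number $n$ of inside zeroes and exactly $\min(n,d)$ further complex parameters, where $d\in\{0,1,\dots,\infty\}$ is an explicit index of the spectral measure. We also find the conditional law of the remaining parameters. In a maximal strip of finite width, under a regularity assumption, there are three possibilities: the outside zeroes determine nothing, or everything, or only the sum of the heights of the inside zeroes modulo the width of the strip. Two integrals of the spectral density decide between them.
\end{abstract}

\maketitle

\section{Introduction}

A Gaussian analytic function whose law is invariant under real shifts is described by its spectral measure. Wiener \cite[Chapter X]{PW} and Feldheim \cite{F1} expressed the horizontal density of the zeroes through this measure. Feldheim also proved that, degenerate cases aside, the density is deterministic exactly when the measure has no atoms. The variance of the number of zeroes in a long rectangle was studied in \cite{F2}. Here we ask how the spectral measure governs the local structure of the zero set: when all zeroes outside a bounded set are revealed, what is the law of those inside?

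Ghosh and Peres \cite{GP} discovered that for the planar Gaussian entire function the outside zeroes determine the number and the sum of the inside zeroes, and nothing more. Ghosh and Krishnapur \cite{GK} found Taylor series for which any given number of power sums is determined, and Gangopadhyay, Ghosh and Tan \cite{GGT} showed that for these series nothing else is. Kiro and Nishry \cite{KN} found Taylor series of infinite order whose inside zeroes are determined completely. At the other extreme, Holroyd and Soo \cite{HS} proved insertion and deletion tolerance for the zeroes of the power series with i.i.d.\ Gaussian coefficients. All these functions are rotation invariant and have regular coefficients.

In this work we solve the problem for all stationary entire functions with continuous spectral measure, with no regularity assumption. We then solve it for a wide class of functions in strips of finite width. Two kinds of rigidity appear which are not described by power sums. In the plane, zeroes of the spectral density may impose linear constraints whose coefficients depend on the outside configuration. In a strip, a quantity with values in a circle may be determined although the number of zeroes is not.

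\subsection{Stationary Gaussian analytic functions}
Let $D_\Delta=\{|\im z|<\Delta\}$, where $0<\Delta\le\infty$. Let $\rho\ne0$ be a positive measure on $\R$ such that
\[
\psi(y)=\int_\R e^{-2y\lm}\,d\rho(\lm)<\infty,\qquad |y|<\Delta .
\]
The stationary Gaussian analytic function (GAF) with spectral measure $\rho$ is
\[
f(z)=\int_\R e^{i\lm z}\,d\xi(\lm),\qquad z\in D_\Delta ,
\]
where $\xi$ is complex Gaussian white noise with $\E|\xi(I)|^2=\rho(I)$. (Our frequency variable is $2\pi$ times that of \cite{F1}.) Its Cameron--Martin space $H$ consists of the functions $F(z)=\int e^{i\lm z}\chi(\lm)\,d\rho(\lm)$ with $\chi\in L^2(\rho)$, normed by $\|F\|_H=\|\chi\|_{L^2(\rho)}$.

\emph{Throughout the paper $\rho$ has no atoms}; this is the ergodic case of \cite{F1}. We write $w$ for the density of the absolutely continuous part of $\rho$. We set $w=\infty$ on a Lebesgue-null set which carries the singular part, and use the conventions $1/0=\infty$ and $1/\infty=0$.

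\subsection{Rigidity and tolerance}
Fix a non-empty open set $\Omega$ whose closure is a compact subset of $D_\Delta$. Let $\Zin$ and $\Zout$ be the sets of zeroes of $f$ in $\Omega$ and in $D_\Delta\setminus\Omega$. Almost surely all zeroes are simple \cite[Chapter 2]{HKPV}.

\begin{defin}
A random quantity is \emph{determined} if it is a.s.\ equal to a measurable function of $\Zout$. The zeroes are \emph{completely rigid} if $\Zin$ is determined.
\end{defin}

Tolerance is the complementary property: given $\Zout$, the inside zeroes are free to move, subject to the determined constraints. Two measures are called \emph{equivalent} if they have the same null sets.

\section{Results and Discussion}

\subsection{Main Theorem}
Let $\Delta=\infty$, and let $J$ be the interior of the convex hull of the support of $\rho$. Below, the least element of an empty set is $\infty$.

\begin{note}[poles]
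For $e\in J$, let $N(e)$ be the least integer $j\ge0$ such that $|\lm-e|^{2j}/w(\lm)$ is integrable near $e$. We call $e$ a \emph{pole} if $N(e)\ge1$.
\end{note}

\begin{note}[the index]\label{note index}
If there are infinitely many poles, put $d(\rho)=\infty$. Otherwise, let $e_1<\dots<e_h$ be the poles and write $J=(e_0,e_{h+1})$. Choose points $m_i\in(e_i,e_{i+1})$ for $0\le i\le h$. We call the intervals
\[
U_i=(e_i,m_i],\qquad U_i'=[m_i,e_{i+1})
\]
\emph{pieces}. The excluded endpoint of a piece, which may be infinite, is its \emph{source}. Let $k(\rho)$ be the least integer $j\ge0$ such that
\begin{equation}\label{eq k}
\int_U\Big(\int_{[e,\lm]}|\lm-t|^{2j}\,d\rho(t)\Big)\frac{d\lm}{w(\lm)}<\infty
\end{equation}
for every piece $U$. Here $e$ is the source of $U$, and $[e,\lm]$ is the interval between $e$ and $\lm$ in either order. This condition does not depend on the choice of the $m_i$. The \emph{index} of $\rho$ is
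\[
d(\rho)=k(\rho)+N(e_1)+\dots+N(e_h).
\]
\end{note}

\begin{note}
Let $n=\#\Zin$. Write $f=pg$, where $p(z)=\prod_{a\in\Zin}(z-a)$. Let $\Pn$ be the space of polynomials of degree less than $n$, and put
\[
W=\{q\in\Pn:\ qg\in H\}.
\]
\end{note}

\begin{thm}\label{main}
Let $f$ be a stationary GAF in $\C$ whose spectral measure $\rho$ has no atoms. Then:

\smallskip\noindent{\rm (i)} The number $n$, the function $|g|$ and the space $W$ are determined, and almost surely
\[
\dim_\C W=\max\big(n-d(\rho),\,0\big).
\]

\noindent{\rm (ii)} There is a determined monic polynomial $p_*$ of degree $n$ such that $p\in p_*+W$ almost surely.

\smallskip\noindent{\rm (iii)} One can choose $p_*$ so that, given $\Zout$, the law of $p$ has density proportional to
\[
\one\{\text{all roots of $p$ lie in }\Omega\}\ \prod_{p(a)=0}|g(a)|^2\ \exp\big(-\|(p-p_*)g\|_H^2\big)
\]
with respect to Lebesgue measure on the affine space $p_*+W$.
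\end{thm}

\begin{cor}
The zeroes are completely rigid if and only if $d(\rho)=\infty$. If there are no poles and $k=k(\rho)<\infty$, then the power sums $\sum_{a\in\Zin}a^j$, $0\le j\le k$, are determined and nothing more is: the conditional law of $p$ is equivalent to Lebesgue measure on the monic polynomials with these power sums and with roots in $\Omega$.
\end{cor}

\begin{proof}
A continuous functional on the entire functions which annihilates $H$ sends $e^{i\lm z}$ to an entire function of $\lm$ that vanishes $\rho$-a.e., hence identically. So $H$ is dense and the law of $f$ has full support. Thus $n$ is unbounded, and the first claim follows. If there are no poles, then $W=\{q:\deg q<n-k\}$ by Lemma \ref{lem W} below, and Newton's identities give the second claim.
\end{proof}

\begin{rmk}\textbf{(the role of poles.)}
Suppose there are finitely many poles, all of order one. Then $W$ consists of the $q$ of degree less than $n-k(\rho)$ for which the Fourier transform of $qg$ vanishes at the poles. The coefficients of these constraints depend on the outside zeroes.

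Integrability of the reciprocal of a spectral density is Kolmogorov's interpolation condition. It was used to prove rigidity by Bufetov, Dabrowski and Qiu \cite{BDQ} and by Lachi\`eze-Rey \cite{LR}, who also counts poles; see \cite{GL} for spectral gaps. In those works the density is the structure factor of the point process. Here it is the spectral density of the underlying function.
\end{rmk}

\subsection{Strips of Finite Width}
Now let $\Delta<\infty$. We assume that
\begin{equation}\label{eq rho}
d\rho(\lm)=\frac{e^{\ph(\lm)}}{\cosh(2\Delta\lm)}\,d\lm,\qquad \lim_{y\to\pm\Delta}\psi(y)=\infty,
\end{equation}
where $\ph$ is a measurable function such that for every $\ep>0$,
\begin{equation}\label{eq reg}
|\ph(\lm)-\ph(t)|\le C_\ep+\ep|\lm-t|,\qquad \lm,t\in\R .
\end{equation}
The condition on $\psi$ makes the strip maximal. Condition \eqref{eq reg} asks for no smoothness: it survives any bounded perturbation of $\ph$. Define
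\begin{gather*}
\omega(s)=\|\ph(\cdot+s)-\ph\|_{L^2(\R)},\\
\cE_0=\int_0^1\omega(s)^2\,ds,\qquad \cE_1=\int_0^1\frac{\omega(s)^2}{s^2}\,ds .
\end{gather*}
For a finite set $Z\subset D_\Delta$, let
\[
\theta(Z)=\sum_{a\in Z}(\im a+\Delta)\pmod{2\Delta}.
\]
Let $\Pi$ be the law of the Poisson process of unit intensity in $\Omega$.

\begin{thm}\label{strip}
Let $f$ be a stationary GAF in $D_\Delta$ satisfying \eqref{eq rho} and \eqref{eq reg}.

\smallskip\noindent{\rm (i)} If $\cE_1<\infty$, then the law of $\Zin$ given $\Zout$ is a.s.\ equivalent to $\Pi$.

\smallskip\noindent{\rm (ii)} If $\cE_0<\infty=\cE_1$, then $\theta(\Zin)$ is determined, and the law of $\Zin$ given $\Zout$ is a.s.\ equivalent to $\Pi$ conditioned on this value of $\theta$.

\smallskip\noindent{\rm (iii)} If $\cE_0=\infty$, then the zeroes are completely rigid.
\end{thm}

\begin{rmk}\textbf{(the intermediate case.)}
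In case (ii) the number of zeroes is not determined. Indeed, for almost every value of $\theta$, the conditioned Poisson law charges all large cardinalities. The $H^{1/2}$-type integral $\cE_1$ is familiar from the theory of dependence between the past and the future of a Gaussian process \cite[Chapter IV]{IR}. This is no accident: $\theta$ records the phase shift which the inside zeroes create between the two ends of the strip.
\end{rmk}

\begin{rmk}\textbf{(scope.)}
We do not treat spectral measures with atoms, the symmetric GAFs of \cite{F1}, or finite strips in which \eqref{eq rho} or \eqref{eq reg} fails.
\end{rmk}

\subsection{Dividing out the Inside Zeroes}\label{sec tools}
In the setting of Theorem \ref{strip} we rescale so that $\Delta=\pi/2$. To a finite set $a=\{a_1,\dots,a_n\}$ we attach the Blaschke product
\[
B_a(z)=\prod_{j=1}^n\frac{e^z-e^{a_j}}{e^z+e^{\bar a_j}} .
\]
It is unimodular on both boundary lines, and
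\begin{equation}\label{eq phase}
B_a(+\infty)=1,\qquad B_a(-\infty)=e^{2i\theta(a)} .
\end{equation}
In this setting we write $f=Bg$ with $B=B_{\Zin}$. Both theorems start from the following fact.

\begin{prop}\label{prop g}
In the setting of either theorem, $|g|$ is determined. If $\Delta=\infty$, so is $n$. The conditional laws of $\Zin$ given $\Zout$ and given $g$ coincide.
\end{prop}

That \emph{all} the zeroes determine $|f|$ was shown in \cite{PV} for hyperbolic GAFs and in \cite{GP} for the planar one.

We shall also use the weighted Kac--Rice formula \cite[Theorems 6.3 and 6.4]{AW}. A non-zero exponential polynomial has countably many zeroes and $\rho$ has no atoms. Hence $(f(a_1),\dots,f(a_n))$ is non-degenerate for distinct $a_j$. Let $\gamma_a$ be its density at the origin, and let $\Pro_a$ be the Gaussian law of $f$ conditioned to vanish at the $a_j$. For measurable $G\ge0$,
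\begin{equation}\label{eq KR}
\E\sum_{a}G(a,f)=\int_{D_\Delta^n}\gamma_a\,\E_a\Big[G(a,f)\prod_{j=1}^n|f'(a_j)|^2\Big]\,da,
\end{equation}
where the sum runs over $n$-tuples of distinct zeroes of $f$.

\section{Examples}

\subsection{Paley--Wiener Process and its Relatives}
Let $d\rho=\one_{[-1,1]}\,d\lm$. Then $d(\rho)=0$, so only the number of zeroes is determined.

For $d\rho=|\lm|^\alpha\one_{[-1,1]}\,d\lm$ with $\alpha>-1$, we have $k(\rho)=0$ and
\[
d(\rho)=N(0)=\lfloor(\alpha+1)/2\rfloor .
\]
In particular, the $j$-th derivative of the Paley--Wiener process has index $j$. Thus a lone critical point in $\Omega$ can be located from the other critical points, while a lone zero cannot be located from the other zeroes.

If $w$ vanishes on a subset of $J$ of positive measure, then $d(\rho)=\infty$. So a gap in the spectrum, or a singular continuous spectrum, gives complete rigidity. This happens already for functions of exponential type.

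\subsection{Fock--Bargmann Space and Stretched Spectra}
Let $d\rho=e^{-|\lm|^\beta}d\lm$ with $\beta>1$. There are no poles, and the integrand in \eqref{eq k} has order $|\lm|^{-(\beta-1)(2j+1)}$ at infinity. Therefore
\[
d(\rho)=k(\rho)=\Big\lfloor\frac{\beta}{2\beta-2}\Big\rfloor .
\]
For $\beta=2$ the zeroes are those of the planar Gaussian entire function. The index is $1$, in agreement with \cite{GP}.

\subsection{Exponential Spectrum}
The case $\ph=0$ of Theorem \ref{strip} is a conformal image of the process treated in \cite{HS}. The hyperbolic GAF of any intensity $\alpha>0$ corresponds to $\Delta=\pi/2$ and $w=|\Gamma(\alpha/2+i\lm)|^2$, and also falls under (i).

For $\ph=|\lm|^\beta$ we are in case (i) if $0<\beta<1/2$ and in case (iii) if $1/2\le\beta<1$. Small perturbations of $\ph=0$ may change the picture as well. For any $\ep\neq0$, the function $\ph=\ep\one_{(0,\infty)}$ gives case (ii), and $\ph=\ep\sin\lm$ gives case (iii).

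\section{Proof of Proposition \ref{prop g} -- Recovering the Modulus}

\subsection{Preliminaries}\label{sec division}
We first describe division by a polynomial on the spectral side, for $\Delta=\infty$. The process $\xi((-\infty,\lm])$ is a complex Brownian motion run with the clock $\rho((-\infty,\lm])$. It is continuous, and it approaches its limits at $\pm\infty$ faster than any exponential. So integration by parts defines the integrals of all exponentials against $\xi$ at once, path by path.

Let $p$ be monic with distinct roots $a_1,\dots,a_n$. Put
\[
X_j(\lm)=\int_{-\infty}^\lm e^{ia_jt}\,d\xi(t),\qquad X=(X_1,\dots,X_n),
\]
so that $X_j(+\infty)=f(a_j)$. Define $A_\lm:\C^n\to\Pn^*$ by
\[
(A_\lm x)(q)=-i\sum_{j=1}^n\frac{q(a_j)}{p'(a_j)}\,e^{-ia_j\lm}x_j .
\]
We identify $\Pn$ and its dual $\Pn^*$ with $\C^n$ through the monomial basis. By Vandermonde's formula,
\begin{equation}\label{eq det}
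|\det A_\lm|^2=\frac{e^{2\lm\sum_j\im a_j}}{\delta(p)},\qquad \delta(p)=\prod_{i<j}|a_i-a_j|^2 .
\end{equation}

Suppose $f=pg$ with $g$ entire. Since $X(+\infty)=0$, integration by parts gives
\[
\frac{f(z)}{z-a_j}=-i\int_\R e^{i\lm z}e^{-ia_j\lm}X_j(\lm)\,d\lm .
\]
Put $u(\lm)=A_\lm X(\lm)$, and write $u_q(\lm)$ for its value on $q\in\Pn$. Expanding $q/p$ in simple fractions, we get
\begin{equation}\label{eq u}
q(z)g(z)=\int_\R e^{i\lm z}u_q(\lm)\,d\lm .
\end{equation}
The path $u$ is continuous, vanishes off $J$, and decays faster than any exponential. By uniqueness of the Fourier transform, \emph{$u$ depends only on $n$ and $g$}. For the same reason,
\begin{equation}\label{eq norm}
\|qg\|_H^2=\int_J\frac{|u_q(\lm)|^2}{w(\lm)}\,d\lm ,
\end{equation}
and $qg\in H$ exactly when the integral is finite (here $0/0=0$).

\subsection{Resampling}
Let $f$ and $\tilde f$ be two copies of the GAF which share $\Zout$ and are conditionally independent given it. A quantity is determined if and only if it a.s.\ takes the same value on both copies. Objects built from $\tilde f$ carry a tilde.

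Put $Y(z)=\log|f(z)|-\E\log|f(z)|$. Since $f(z)/\sqrt{\psi(\im z)}$ is a standard complex Gaussian, the law of $Y(z)$ does not depend on $z$ and has finite variance. We have $\log|\tilde f/f|=\tilde Y-Y$. The function $\eta=\log|\tilde g/g|$ is harmonic in $D_\Delta$, and we must show that it vanishes.

\smallskip\noindent\emph{The case $\Delta=\infty$.}
Here $\tilde Y-Y=\eta+\log|\tilde p/p|$. By Fatou's lemma, there are a.s.\ radii $R_j\to\infty$ along which the circular means of $|\tilde Y-Y|$ are bounded. The mean of $\tilde Y-Y$ over a large circle of radius $R$ is $\eta(0)+(\tilde n-n)\log R$. Hence $\tilde n=n$. Then $\log|\tilde p/p|$ tends to zero at infinity, so the means of $|\eta|$ are bounded along $R_j$. By Poisson's formula, $\eta$ is constant.

Thus $\tilde f=c(p+q)g$ for some random $c\in\C$ and $q\in\Pn$. By \eqref{eq u},
\[
d\tilde\xi=c\,(d\xi+u_q\,d\lm).
\]
Take a compact interval $I$ with $\rho(I)>0$. Along its dyadic partitions $\{I_l\}$, both $\sum|\xi(I_l)|^2$ and $\sum|\tilde\xi(I_l)|^2$ tend to $\rho(I)$ in probability, while $\sum|\int_{I_l}u_q|^2\to0$. So $|c|=1$.

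\smallskip\noindent\emph{The case $\Delta<\infty$.}
Here $\tilde Y-Y=\eta+\log|\tilde B/B|$. By Fubini's theorem, $|\eta(x+iy)|/(1+x^2)$ is a.s.\ integrable over the strip. By the mean value property, $\eta=O(1+x^2)$ in each smaller strip, and so $\eta$ is the Poisson integral of its boundary values there. Let $\varpi_y$ be the harmonic measure of $D_y$ at a fixed point $z_0$. As $|B|$ and $|\tilde B|$ tend to $1$ uniformly at the boundary,
\begin{equation}\label{eq eta}
\eta(z_0)=\lim_{y\uparrow\Delta}\int(\tilde Y-Y)\,d\varpi_y\qquad\text{a.s.}
\end{equation}

Since $\psi\to\infty$, the unit vectors $e^{i\lm z}/\sqrt{\psi(\im z)}$ tend weakly to zero in $L^2(\rho)$ as $|\im z|\to\Delta$, uniformly in $\re z$. So $Y(z)$ is asymptotically independent of any finite family of Wiener integrals. Bounded functions of such families are dense in $L^2(\sigma(f))$, and therefore $Y(z)\to0$ weakly in $L^2(\Pro)$, uniformly in $\re z$. The same holds for $\tilde Y$. Thus the integrals in \eqref{eq eta} tend to zero weakly in $L^2(\Pro)$, and their almost sure limit is zero.

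\smallskip
In both cases $|g|$ is determined. Conversely, $\Zout$ is the zero set of $|g|$. Finally, $(\Zin,g)$ and $(\Zin,e^{it}g)$ have the same law for every real $t$, so conditioning on $g$ gives the same law of $\Zin$ as conditioning on $|g|$. \hfill$\Box$

\medskip
From now on $f$ and $\tilde f$ denote two copies which \emph{share $g$} and are conditionally independent given it. By Proposition \ref{prop g}, a function of $\Zin$ is determined if it agrees on these two copies.

\section{Proof of Theorem \ref{strip} -- Strips of Finite Width}

\subsection{Preliminaries}
The function $\omega$ is even and subadditive. If it is integrable over some interval, then averaging $\omega(s)\le\omega(s+t)+\omega(t)$ over $t$ shows that it is bounded near the origin. Hence
\begin{equation}\label{eq omega}
\omega\text{ integrable on some interval}\quad\Longrightarrow\quad\omega(s)\le C(1+|s|).
\end{equation}
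In particular, rescaling to $\Delta=\pi/2$ does not affect the convergence of $\cE_0$ or $\cE_1$.

Let $\mathcal R$ be the algebra of rational functions of $e^z$ with no poles in the closed strip and with finite limits at $\pm\infty$. If $R\in\mathcal R$, then $R'(z)=O(e^{-|\re z|})$ in some wider strip $|\im z|\le\pi/2+\ep$. Write $R(x)=\int e^{isx}\widehat R(s)\,ds$ in the sense of distributions. Then
\begin{equation}\label{eq Rhat}
is\widehat R(s)=\frac1{2\pi}\int_\R R'(x)e^{-isx}\,dx .
\end{equation}
This function is real-analytic, is $O(e^{-(\pi/2+\ep)|s|})$, and equals $\frac1{2\pi}(R(+\infty)-R(-\infty))$ at $s=0$. So $\widehat R$ is a multiple of the Dirac mass plus a principal value kernel. The kernel is bounded if $R(+\infty)=R(-\infty)$.

Call an operator $T$ on $L^2(\R)$ \emph{local} if the norms of its blocks $\one_{[i,i+1)}T\one_{[j,j+1)}$ are $O(e^{-\ep|i-j|})$ for some $\ep>0$. Local operators are bounded, and form an algebra closed under adjoints. By \eqref{eq reg}, conjugation by $e^{\ph/2}$ is an automorphism of this algebra. It preserves rank, as one sees by testing on compactly supported functions. With $c(\lm)=\cosh\pi\lm$, put
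\begin{gather*}
T^\circ_Rv=c^{1/2}\,\big(\widehat R*(c^{-1/2}v)\big),\\
T_R=e^{-\ph/2}\,T_R^\circ\, e^{\ph/2},\qquad T'_R=e^{\ph/2}\,T_R^\circ\, e^{-\ph/2}.
\end{gather*}
Convolution with $\widehat R$ is bounded, and $c(\lm)/c(t)\le e^{\pi|\lm-t|}$. So these three operators are local. We identify $v\in L^2(\R)$ with $\int e^{i\lm z}v\sqrt w\,d\lm\in H$. Then $T_R$ is multiplication by $R$ in $H$.

For $\ph=0$ the space $H$ is the Hardy space of the strip, with squared norm
\begin{equation}\label{eq hardy}
\frac1{4\pi}\sum_\pm\int_\R|F(x\pm i\pi/2)|^2\,dx .
\end{equation}
So if $B$ is a Blaschke product of degree $n$, then $T^\circ_B$ is an isometry whose range has codimension $n$. Conjugating by $e^{\ph/2}$, we obtain
\begin{equation}\label{eq inverse}
(T_B')^*\,T_B=I,\qquad \operatorname{rank}\big(I-T_B\,(T_B')^*\big)=n .
\end{equation}

\subsection{Rigidity (statements (ii) and (iii))}
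Write $f=Bg$ and $\tilde f=\tilde Bg$. The difficulty is that $B$ and $\tilde B$ depend on $f$. The next lemma overcomes it.

\begin{lem}\label{lem polar}
Let $\mathcal L$ be a finite-dimensional space of bounded operators on $H$, and let $H_0\subset H$ be a dense subspace. Let $\mathcal G$ be the set of finite sums $G=\sum\langle\cdot,x_l\rangle y_l$ with $x_l,y_l\in H_0$ and $\|G\|_{\HS}\le1$. Let $\Gamma$ be a random element of $\mathcal L$ such that the family $\{\tr G\Gamma\}_{G\in\mathcal G}$ is bounded in probability. Then $\Gamma$ is a.s.\ Hilbert--Schmidt.
\end{lem}

\begin{proof}
The functionals $\tr(G\,\cdot)$, $G\in\mathcal G$, form a convex balanced set $K\subset\mathcal L^*$. Its polar is the Hilbert--Schmidt unit ball of $\mathcal L$. Suppose $\ell\in\mathcal L^*$ vanishes on the Hilbert--Schmidt elements. By the bipolar theorem, all multiples of $\ell$ lie in the closure of $K$. So the multiples of $\ell(\Gamma)$ are bounded in probability, and $\ell(\Gamma)=0$ a.s. It remains to apply this to a basis of such functionals.
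\end{proof}

\begin{lem}\label{lem HS}
Almost surely, $T_BT_B^*-T_{\tilde B}T_{\tilde B}^*$ is Hilbert--Schmidt.
\end{lem}

\begin{proof}
We work on the event $\deg B+\deg\tilde B=N$, for a fixed $N$. Let $O$ be the product of the denominators of $B$ and $\tilde B$, divided by $(1+e^z)^N$. Both $O$ and $1/O$ belong to $\mathcal R$, so $T_O$ is invertible. The functions $OB$ and $O\tilde B$ lie in the span of the \emph{deterministic} functions $R_j=e^{jz}(1+e^z)^{-N}$, $0\le j\le N$, and
\begin{equation}\label{eq cross}
(OB)\,\tilde f=(O\tilde B)\,f .
\end{equation}

Let $H_0$ be the span of the reproducing kernels of $H$. For $G\in\mathcal G$, the form $\langle GF_1,F_2\rangle$ involves finitely many point values, so it makes sense for all analytic $F_1,F_2$. The Gaussian quadratic form $\langle G(R_if),R_jf\rangle$ has mean $\tr(GT_{R_i}T_{R_j}^*)$ and variance $\|T_{R_j}^*GT_{R_i}\|_{\HS}^2$. This variance is bounded uniformly in $G$. The same holds for $\tilde f$.

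Evaluate $\langle GF,F\rangle$ on both sides of \eqref{eq cross} and expand in the $R_j$. For
\[
\Gamma=T_{OB}T_{OB}^*-T_{O\tilde B}T_{O\tilde B}^*=T_O\big(T_BT_B^*-T_{\tilde B}T_{\tilde B}^*\big)T_O^*,
\]
we find that $\tr G\Gamma$ is a linear combination of the centered quadratic forms, with random coefficients which do not depend on $G$. So Lemma \ref{lem polar} applies, with $\mathcal L$ the span of the $T_{R_i}T_{R_j}^*$.
\end{proof}

Multiply the operator of Lemma \ref{lem HS} by $(T'_{\tilde B})^*$ on the left and by $T_B'$ on the right. By \eqref{eq inverse}, the result is
\[
e^{-\ph/2}\,\Theta\, e^{\ph/2}-e^{\ph/2}\,\Theta\, e^{-\ph/2},\qquad \Theta=(T^\circ_{\tilde B})^*\,T^\circ_B .
\]
Let $M_\pm(x)=(B/\tilde B)(x\pm i\pi/2)$. By \eqref{eq hardy}, the kernel of $\Theta$ off the diagonal is
\[
\Theta(\lm,t)=\frac{e^{-\pi(\lm+t)/2}\,\widehat{M_+}(\lm-t)+e^{\pi(\lm+t)/2}\,\widehat{M_-}(\lm-t)}{2\sqrt{c(\lm)c(t)}} .
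\]
A Hilbert--Schmidt operator has a square integrable kernel, and $|2\sinh(x/2)|\ge|x|$. Hence, almost surely,
\begin{equation}\label{eq Theta}
\iint|\Theta(\lm,t)|^2\,|\ph(\lm)-\ph(t)|^2\,d\lm\,dt<\infty .
\end{equation}
Formula \eqref{eq Rhat} holds for $M_\pm$ too, and the functions $s\widehat{M_\pm}(s)$ are real-analytic.

Suppose $\theta(\Zin)\ne\theta(\tilde Z_{\mathrm{in}})$. By \eqref{eq phase}, the two functions $s\widehat{M_\pm}(s)$ have the same non-zero limit at $s=0$. Then $|\Theta(\lm,t)|\ge c_0/|\lm-t|$ whenever $|\lm-t|$ is small, uniformly in $\lm$. By \eqref{eq Theta} and \eqref{eq omega}, $\cE_1<\infty$. So if $\cE_1=\infty$, then $\theta(\Zin)$ is determined.

Suppose only that $B\ne\tilde B$. Then neither $M_+$ nor $M_-$ is constant, so there is a compact interval $I\not\ni0$ on which neither $\widehat{M_+}$ nor $\widehat{M_-}$ vanishes. Thus $|\Theta(\lm,t)|\ge c_0>0$ when $\lm-t\in I$ and $|\lm|$ is large. As $\ph$ is locally bounded, \eqref{eq Theta} gives $\int_I\omega^2<\infty$, and then $\cE_0<\infty$ by \eqref{eq omega}. This proves (iii).

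\subsection{Tolerance (statements (i) and (ii))}
For a finite set $a$, let $\mu_a$ be the law of $f/B_a$ under $\Pro_a$. The Cameron--Martin space of $\Pro_a$ is $\{F\in H:F|_a=0\}$. It has codimension $\#a$ and contains $B_aH$, so by \eqref{eq inverse} it equals $B_aH$. Hence $\mu_a$ is a centered Gaussian measure whose Cameron--Martin space is $H$, with the equivalent norm $\|T_{B_a}F\|_H$. By the Feldman--H\'ajek theorem \cite[Chapter 6]{Bog}, $\mu_a$ and $\mu_b$ are equivalent provided that
\begin{equation}\label{eq FH}
T_{B_a}^*T_{B_a}-T_{B_b}^*T_{B_b}\quad\text{is Hilbert--Schmidt.}
\end{equation}

For a Blaschke product $B$, the operator $T_B-T_B^\circ$ has kernel
\[
T^\circ_B(\lm,t)\big(e^{(\ph(t)-\ph(\lm))/2}-1\big),
\]
since the Dirac masses cancel. By \eqref{eq reg} and \eqref{eq Rhat}, for some $\ep>0$ its modulus is at most
\[
C\,|\lm-t|^{-1}e^{-\ep|\lm-t|}\,|\ph(\lm)-\ph(t)| .
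\]
The factor $|\lm-t|^{-1}$ may be dropped if $B(-\infty)=1$. By \eqref{eq omega}, the kernel is square integrable if $\cE_1<\infty$, and also if $\cE_0<\infty$ and $B(-\infty)=1$. In both cases $T_B^*T_B-I$ is Hilbert--Schmidt, because $T_B^\circ$ is an isometry.

So in case (i), \eqref{eq FH} holds for all $a,b$. In case (ii), let $\theta(a)=\theta(b)$. Choose a Blaschke product $B_0$ such that $B_0B_a$ and $B_0B_b$ equal $1$ at $-\infty$. The operator in \eqref{eq FH} becomes Hilbert--Schmidt when multiplied by $T_{B_0}^*$ on the left and by $T_{B_0}$ on the right. By \eqref{eq inverse}, $T_{B_0}$ is invertible modulo operators of finite rank. So \eqref{eq FH} holds again.

By \eqref{eq KR}, the joint law of $(\Zin,g)$ is equivalent to
\[
\one\{g\ne0\text{ in }\Omega\}\ \Pi(da)\,\mu_a(dg).
\]
In case (i) we may replace $\mu_a$ by $\mu_\emptyset$ without changing the null sets, which proves (i). In case (ii) we may replace $\mu_a$ by its average over $\Pi(\,\cdot\mid\theta)$, which depends only on $\theta(a)$. So the law of $\Zin$ given $(g,\theta)$ is equivalent to $\Pi(\,\cdot\mid\theta)$. Since $\theta$ is determined, (ii) follows. \hfill$\Box$

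\section{Proof of Theorem \ref{main} -- Entire Functions}

The path $u$ of Section \ref{sec division} solves a linear stochastic differential equation in the frequency variable, whose coefficients are those of $p$. Recovering $p$ from $g$ is therefore a problem of stochastic regression, of the kind studied by Lai and Wei \cite{LW}. The unusual feature is that the information accumulates at the starting points of the equation, which are the sources.

\subsection{Preliminaries}
The first assertion of (i) follows from Proposition \ref{prop g}. Fix $n\ge1$; we work on the event $\#\Zin=n$. The passage from roots to coefficients gives $dp=\delta(p)\,da$, and $\prod|f'(a_j)|^2=\delta(p)^2\prod|g(a_j)|^2$. So by \eqref{eq KR}, the law of $(p,f)$ on our event is
\begin{equation}\label{eq law}
\Xi(p,g)\,\delta(p)\,\gamma_a\ dp\ \Pro_a(df),
\end{equation}
where
\[
\Xi(p,g)=\one\{\text{all roots of $p$ lie in }\Omega\}\,\one\{g\ne0\text{ in }\Omega\}\prod_{p(a)=0}|g(a)|^2 .
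\]

For fixed $p$ and unconditioned noise, the process $X$ has independent increments. Its increment over any interval of positive $\rho$-measure is non-degenerate in $\C^n$. Consequently:
\begin{enumerate}
\item[(ND)] If $\lm_1<\dots<\lm_l$ cut $\R$ into intervals of positive $\rho$-measure, then under $\Pro_a$ the Gaussian vector $(u(\lm_1),\dots,u(\lm_l))$ is non-degenerate.
\end{enumerate}

Our two copies are $f=pg$ and $\tilde f=\tilde pg$. Put $\tilde q=\tilde p-p\in\Pn$. By \eqref{eq u}, $d\tilde\xi=d\xi+u_{\tilde q}\,d\lm$. Approximation by step functions gives
\begin{equation}\label{eq shift}
\int\chi\,d\tilde\xi-\int\chi\,d\xi=\int\chi\,u_{\tilde q}\,d\lm\qquad\text{a.s.,}
\end{equation}
for each deterministic $\chi\in L^2(\rho)\cap L^1(d\lm)$.

\subsection{Infinitely many poles}
Let $e$ be a pole. Put $\chi=\min(1/w,M)\,\one_{(e-\ep,e+\ep)}$ and $\kappa=\int\chi\,d\lm$. Then $\int\chi^2d\rho\le\kappa$, and $\kappa\to\infty$ as $M\to\infty$. Apply \eqref{eq shift} to $\chi/\kappa$, and let $M\to\infty$ and then $\ep\to0$. The left side tends to zero in probability, so $u_{\tilde q}(e)=0$ a.s. Also, by \eqref{eq norm}, $u_q(e)=0$ for every $q\in W$.

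Suppose there are infinitely many poles. We find a countable set of poles such that, a.s., $u_q$ vanishes on this set only for $q=0$. Then $W=\{0\}$ and $\tilde p=p$, which is the theorem in this case.

If $\rho$ charges every subinterval of $J$, take any $n$ poles. By (ND) and \eqref{eq law}, the values of $u$ at these poles a.s.\ span $\Pn^*$.

Otherwise $\rho(I)=0$ for some open interval $I\subset J$. Every point of $I$ is a pole, and we take the rational ones. The vector $X$ is constant on $I$, and by (ND) its coordinates are a.s.\ non-zero. The exponentials $e^{-ia_j\lm}$ are linearly independent on $I$. So $u_q|_I=0$ forces $q(a_j)=0$ for all $j$, that is, $q=0$.

\smallskip
From now on there are finitely many poles, and we use Notation \ref{note index}. In particular, $w>0$ a.e.\ on $J$, and $1/w$ is integrable on compact subsets of each piece.

\subsection{Cutting the spectrum into pieces}
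Let $p$ have distinct roots. Let $s=(s_1,\dots,s_h)\in(\Pn^*)^h$; these will be the values of $u$ at the poles. On a piece $U$ with source $e$, define the \emph{free path}, driven by unconditioned noise $\xi$, by
\begin{equation}\label{eq free}
u_q(\lm)=v_q(\lm)+\int_e^\lm\kappa_q(\lm-t)\,d\xi(t),\qquad \lm\in U .
\end{equation}
Here the integral is oriented, and
\[
\kappa_q(x)=-i\sum_j\frac{q(a_j)}{p'(a_j)}e^{-ia_jx}.
\]
We take $v(\lm)=A_\lm A_{e_i}^{-1}s_i$ if $e$ is the pole $e_i$, and $v=0$ if $e$ is an endpoint of $J$. The path of Section \ref{sec division} satisfies the same formula with $s_i=u(e_i)$, but its noise is conditioned.

Let $\nu^U_{p,s}$ be the law of the free path. On each piece, time runs \emph{away from the source}, so the free path is adapted. Differentiating \eqref{eq free}, we get
\begin{equation}\label{eq sde}
\begin{gathered}
du_{z^l}=-i\,u_{z^{l+1}}\,d\lm\quad(l<n-1),\\
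i\,du_{z^{n-1}}+u_{p-z^n}\,d\lm=d\xi .
\end{gathered}
\end{equation}
Thus $p$ and the path determine the noise on $U$. The solutions of the homogeneous system are exponential polynomials. So the free path is the only solution of \eqref{eq sde} with the prescribed value at $e$ or, if $e=\pm\infty$, the only one which decays faster than any exponential.

The terminal value $x=u(m_i)$ of a free path has a positive Gaussian density. Write $\nu^U_{p,s}=\int\nu^{U,x}_{p,s}\,dx$, where $\nu^{U,x}_{p,s}$ is this density times the conditional law given $x$. We glue the pieces into a finite measure on paths over $J$:
\[
\Lambda_{p,s}=\bigotimes_{i=0}^h\int\nu^{U_i,x}_{p,s}\otimes\nu^{U_i',x}_{p,s}\,dx .
\]
Its marginal on each piece $U$ is equivalent to $\nu^U_{p,s}$.

\begin{lem}\label{lem glue}
Let $c=2\sum_{i=0}^hm_i-2\sum_{i=1}^he_i$. On the event $\#\Zin=n$, the law of $(p,s,u)$ is
\[
\Xi(p,g)\,e^{c\sum_j\im a_j}\ dp\ ds\ \Lambda_{p,s}(du).
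\]
\end{lem}

\begin{proof}
By \eqref{eq law}, it suffices to compare $\delta(p)\gamma_a\Pro_a$ with $\int\Lambda_{p,s}\,ds$. Given the values of $u$ at the poles and at the points $m_i$, both measures are the same product of Gaussian bridges. So we compare the densities of these values.

Let $\Upsilon$ be the product, over all pieces, of the densities of the corresponding increments of $X$. The two densities are
\[
\delta(p)\,\Upsilon\prod_{i=1}^h|\det A_{e_i}|^{-2}\prod_{i=0}^h|\det A_{m_i}|^{-2}
\quad\text{and}\quad
\Upsilon\prod_{i=0}^h|\det A_{m_i}|^{-4}.
\]
By \eqref{eq det}, their ratio is $e^{c\sum\im a_j}$.
\end{proof}

\subsection{The space $W$ (statement (i))}
Write $k=k(\rho)$, $d=d(\rho)$, and $V_U(q)=\int_U|u_q|^2w^{-1}d\lm$. Let $W(p,s)$ be the space of $q\in\Pn$ such that $q=0$ or $\deg q<n-k$, and
\begin{equation}\label{eq constraints}
s_i(z^lq\bmod p)=0,\qquad 1\le i\le h,\quad 0\le l<N(e_i).
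\end{equation}

\begin{lem}\label{lem W}
We have $q\in W(p,s)$ if and only if $V_U(q)$ has finite mean under $\nu^U_{p,s}$ for every piece $U$. Moreover, $W=W(p,s)$ for $\Lambda_{p,s}$-almost every path. For almost every $s$, $\dim W(p,s)=\max(n-d,0)$.
\end{lem}

\begin{proof}
By \eqref{eq free}, the mean of $V_U(q)$ is
\[
\int_U\frac{|v_q|^2}{w}\,d\lm+\int_U\Big(\int_{[e,\lm]}|\kappa_q(\lm-t)|^2\,d\rho(t)\Big)\frac{d\lm}{w(\lm)} .
\]
On the two pieces with source $e_i$, the function $v_q$ is the same exponential polynomial, and $v_q^{(l)}(e_i)=(-i)^ls_i(z^lq\bmod p)$. So the first terms are all finite exactly when \eqref{eq constraints} holds.

The sum $\sum_ja_j^lq(a_j)/p'(a_j)$ is the coefficient of $1/z$ in the expansion of $z^lq/p$ at infinity. Hence, for $q\ne0$, the function $\kappa_q$ vanishes at the origin to order exactly $j=n-1-\deg q$. By Lemma \ref{lem tail} in the appendix, the second terms are all finite exactly when $j\ge k$. This proves the first claim.

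The random subspace $\{q:V_U(q)<\infty\}$ depends only on the noise in an arbitrarily small neighborhood of the source. By Kolmogorov's zero-one law it is $\nu^U_{p,s}$-a.s.\ constant. If $V_U(q)$ is a.s.\ finite, then it has finite mean, by Fernique's theorem \cite[Chapter 2]{Bog}. Together with \eqref{eq norm}, this proves the second claim.

For the last claim we may assume $k<n$. The constraints \eqref{eq constraints} are linear in $s$, so their rank on $\mathcal P_{n-k}$ takes its maximal value for almost every $s$. This value is at most $r=\min(\sum N(e_i),n-k)$. To see that it equals $r$, choose disjoint sets $R_i$ of roots of $p$ with $\#R_i\le N(e_i)$ and $\sum\#R_i=r$. Put $s_i(q)=\sum_{a\in R_i}q(a)$. Then \eqref{eq constraints} says that $q$ vanishes on $\bigcup R_i$, and these are $r$ independent conditions.
\end{proof}

Statement (i) follows from Lemmas \ref{lem glue} and \ref{lem W}.

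\subsection{Rigidity (statement (ii))}

\begin{prop}\label{prop rigid}
Almost surely, $\tilde q=\tilde p-p$ belongs to $W$.
\end{prop}

\begin{proof}
Fix a piece $U$ with source $e$. We must show that $V_U(\tilde q)<\infty$. Let $I_1\subset I_2\subset\cdots$ be compact intervals which exhaust $U$ and contain its terminal point. For $r\in\Pn$, put
\[
V_j(r)=\int_{I_j}\frac{|u_r|^2}{w}\,d\lm,\qquad S_j(r)=\int_{I_j}\frac{\overline{u_r}}{w}\,d\xi .
\]
The second integral is an It\^o integral under the \emph{reference law} $\pi(dp,ds)\,\nu^U_{p,s}(du)$, where $\pi$ is any probability measure equivalent to Lebesgue measure. We define it on a basis and extend it antilinearly in $r$.

By Lemma \ref{lem glue}, the true law of $(p,s,u|_U)$ is absolutely continuous with respect to the reference law. So $S_j$ is defined under the true law. Convergence and boundedness in probability also pass from the reference law to the true one. Define $\tilde S_j$ in the same way from $(\tilde p,s,u|_U)$.

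Since $u_r$ is continuous, $S_j(r)$ is the limit in probability of the sums $\sum_I\overline{u_r(t_I)}\int_Iw^{-1}d\xi$ over fine partitions of $I_j$, where $t_I$ is the endpoint of $I$ nearer to $e$. Applying \eqref{eq shift} to each term, we get $\tilde S_j(r)-S_j(r)=\int_{I_j}u_{\tilde q}\,\overline{u_r}\,w^{-1}d\lm$ for all $r$. In particular,
\begin{equation}\label{eq key}
V_j(\tilde q)=\tilde S_j(\tilde q)-S_j(\tilde q).
\end{equation}

Call a measurable function of the path a \emph{germ function} if it takes the same value on any two paths which agree near $e$ in $U$. If $r$ is a germ function with values in $\Pn$, then it is known before the interval $I_j$ begins. So for each $\zeta\in\C$, the variable $\exp\big(2\re(\zeta S_j(r))-|\zeta|^2V_j(r)\big)$ has mean at most $1$ under the reference law. Taking $\zeta=\pm\ep,\pm i\ep$, we see that for every $\ep>0$,
\begin{equation}\label{eq mart}
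|S_j(r)|\le\ep V_j(r)+O_\Pro(1),
\end{equation}
where $O_\Pro(1)$ is bounded in probability as $j\to\infty$. The same bound holds for $\tilde S_j(r)$.

Now let $L\subset\Pn$ be a random subspace which is a germ function and a.s.\ contains $\tilde q$. Choose an orthonormal basis $\{r_l\}$ of $L$ as a measurable function of $L$, and put $\tau_j=\sum_lV_j(r_l)$. Expanding $\tilde q$ in this basis and using \eqref{eq key} and \eqref{eq mart}, we obtain
\[
V_j(\tilde q)\le|\tilde q|\,\big(2\ep\,\tau_j+O_\Pro(1)\big)\qquad\text{for every }\ep>0 .
\]
So on the event $\{\tau_j\to\infty\}$, the ratio $V_j(\tilde q)/\tau_j$ tends to zero in probability. It therefore tends to zero a.s.\ along some deterministic subsequence. On this event, set
\[
L'=\{r\in L:\ V_j(r)/\tau_j\to0\text{ along the subsequence}\},
\]
and off it set $L'=L$.

The set $L'$ is a subspace, because $V_j^{1/2}$ is a seminorm. It a.s.\ contains $\tilde q$. It is a germ function, because changing the path away from $e$ changes $V_j(r)$ by a bounded amount. If $\tau_j\to\infty$, then $L'\neq L$, because $\sum_lV_j(r_l)/\tau_j=1$.

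Start from $L=\Pn$ and repeat this step $n$ times. At each step, either the dimension drops or $V_U$ is finite on the whole subspace. So $V_U$ is finite on the last subspace, which contains $\tilde q$.
\end{proof}

By Proposition \ref{prop rigid}, the affine space $p+W$ is the same for both copies. It is therefore the affine hull of the support of the conditional law of $p$, translated by $W$, and is determined by Proposition \ref{prop g}. This proves (ii). If $n\le d$, then $W=\{0\}$ and the proof is complete.

\subsection{The conditional density (statement (iii))}
Assume $n>d$.

\begin{lem}\label{lem girsanov}
Let $q\in W(p,s)$, and suppose that both $p$ and $p+q$ have distinct roots. Then
\[
\Lambda_{p+q,s}=\exp\big(-2\re S(q)-\|qg\|_H^2\big)\,\Lambda_{p,s},
\]
where $S(q)$ is a function of $p$, $s$ and the path which is antilinear in $q$.
\end{lem}

\begin{proof}
Fix a piece $U$ and work under $\nu^U_{p,s}$. By Lemma \ref{lem W}, $V_U(q)$ has finite mean, so the It\^o integral $S_U(q)=\int_U\overline{u_q}\,w^{-1}d\xi$ exists.

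Split $U$ into finitely many intervals $I$ with $\E\int_I|u_q|^2w^{-1}d\lm<1/2$. Each of these integrals is the squared norm of a Gaussian vector, so its exponential has finite mean. This is Novikov's condition on each interval. By Girsanov's theorem \cite[Theorem 3.5.1 and Corollary 3.5.14]{KS},
\[
\exp\big(-2\re S_U(q)-V_U(q)\big)\,\nu^U_{p,s}
\]
is a probability measure, under which $d\xi+u_q\,d\lm$ is white noise with control measure $\rho$ on $U$.

The path solves \eqref{eq sde} with $p+q$ in place of $p$ and with this new noise. Its behavior at the source is unchanged. By uniqueness, the new measure is $\nu^U_{p+q,s}$. The same density then relates $\nu^{U,x}_{p+q,s}$ to $\nu^{U,x}_{p,s}$ for almost every $x$. Gluing the pieces and using \eqref{eq norm} gives the lemma, with $S=\sum_US_U$.
\end{proof}

It remains to disintegrate $dp$ along the spaces $p+W(p,s)$. Fix $s$, and write $s_i^p(r)=s_i(r\bmod p)$ for any polynomial $r$. Let $\Phi(p)\in\C^d$ consist of the coefficients of $z^{n-1},\dots,z^{n-k}$ in $p$, and of the numbers $s_i^p(z^{n+l})$ for $1\le i\le h$ and $0\le l<N(e_i)$. This is a polynomial map.

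\begin{lem}\label{lem fibre}
The fibre of $\Phi$ through $p$ is $p+W(p,s)$. The kernel of $D\Phi(p)$ is $W(p,s)$, and $\det(D\Phi\,D\Phi^*)$ is constant on each fibre.
\end{lem}

\begin{proof}
The functionals $s_i^p$ and $s_i^{p+q}$ agree on $\Pn$. The polynomials $z^l(p+q)$, $l<N(e_i)$, span a complement of $\Pn$ in $\mathcal P_{n+N(e_i)}$. On them $s_i^{p+q}$ vanishes, while $s_i^p$ takes the values $s_i^p(z^lq)$. So the two functionals agree on $\mathcal P_{n+N(e_i)}$, for all $i$, exactly when \eqref{eq constraints} holds. This identifies the fibres.

Let $\dot s_i$ be the derivative of $s_i^p$ in the direction $q$. It vanishes on $\Pn$. Differentiating the identity $s_i^p(z^lp)=0$ gives $\dot s_i(z^lp)=-s_i^p(z^lq)$. As $p$ is monic, the numbers $\dot s_i(z^{n+l})$ are obtained from the numbers $-s_i^p(z^lq)$ by a triangular matrix with unit diagonal.

So, up to a left factor whose determinant has modulus one, $D\Phi(p)$ sends $q$ to its top $k$ coefficients and the numbers $s_i^p(z^lq)$. This linear map has kernel $W(p,s)$. It depends on $p$ only through $\Phi(p)$, since $\deg(z^lq)<n+N(e_i)$.
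\end{proof}

By Lemma \ref{lem W}, $D\Phi$ has rank $d$ for almost all $(p,s)$. Put $t=\Phi(p)$. On almost every fibre, choose measurably a base point $p_0=p_0(s,t)$ with distinct roots, and write $p=p_0+q$. By the coarea formula and Lemma \ref{lem fibre},
\[
dp=C(s,t)\,dq\,dt,
\]
where $dq$ is Lebesgue measure on $W(p_0,s)$.

The sum $\sum\im a_j$ is a real-affine function of $p$. Hence, by Lemmas \ref{lem glue} and \ref{lem girsanov}, the law of $(q,u)$ given $(s,t)$ is proportional to
\[
\Xi(p_0+q,g)\,\exp\big(\ell(q)-\|qg\|_H^2\big)\ dq\ \Lambda_{p_0,s}(du),
\]
where $\ell$ is a real-linear functional depending on $(s,t,u)$. Now $s$ and $u$ are functions of $g$, and so is $t$, by Proposition \ref{prop rigid} and Lemma \ref{lem fibre}. So the factor in front of $dq$ is, up to normalization, the density of $q$ given $g$.

The form $\|qg\|_H^2$ is positive definite on $W$. Thus $\ell(q)=2\re\langle qg,q_*g\rangle_H$ for a unique $q_*\in W$. Completing the square gives the density in (iii), with $p_*=p_0+q_*$. Finally, $p_*$ can be read off from $|g|$ and the conditional law of $p$. So it is determined, by Proposition \ref{prop g}. \hfill$\Box$

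\appendix

\section{Only the Order of Vanishing Matters}

The following lemma is the reason why Theorem \ref{main} needs no regularity of $\rho$ at infinity.

\begin{lem}\label{lem tail}
Let $U$ be a piece with source $e$. Let $\kappa$ be an entire function of exponential type which vanishes at the origin to order exactly $j\ge0$. The convergence of
\[
\int_U\Big(\int_{[e,\lm]}|\kappa(\lm-t)|^2\,d\rho(t)\Big)\frac{d\lm}{w(\lm)}
\]
depends on $\kappa$ only through $j$, and convergence for $j$ implies convergence for $j+1$.
\end{lem}

\begin{proof}
Let $\sigma$ be the image of the measure $d\rho(t)\,d\lm/w(\lm)$ on $\{\lm\in U,\ t\in[e,\lm]\}$ under the map $(\lm,t)\mapsto|\lm-t|$. If the integral converges for some $\kappa$, then $\sigma([\ep,4\ep])<\infty$ for all small $\ep>0$. It suffices to deduce from this that
\begin{equation}\label{eq tail}
\int_{2\ep}^\infty e^{Cx}\,d\sigma(x)<\infty\qquad\text{for every }C,
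\end{equation}
for then only the behavior of $\kappa$ near the origin matters.

If $e$ is finite, \eqref{eq tail} is clear, since $1/w$ is integrable on $U$ away from $e$. So let $U=[m,\infty)$; the case $e=-\infty$ is symmetric. For $i\ge0$, put $I_i=[m+i\ep,m+(i+1)\ep)$ and
\[
x_{i,l}=\ep^{-2}\,\rho(I_l)\int_{I_i}\frac{d\lm}{w}.
\]
By the Cauchy--Schwarz inequality, $x_{r,r}\ge1$. Therefore
\[
x_{i,l}\le x_{i,l}\,x_{r,r}=x_{i,r}\,x_{r,l}.
\]
Since $\sigma([\ep,4\ep])<\infty$, the series $\Sigma=\sum_i(x_{i,i+2}+x_{i,i+3})$ converges.

For $l\ge2$, go from $i$ to $i+l$ in $b=\lfloor l/2\rfloor$ steps of length $2$ or $3$. This bounds $x_{i,i+l}$ by a product of $b$ distinct terms of the series, and different $i$ give different sets of terms. Hence $\sum_ix_{i,i+l}\le\Sigma^b/b!$. The integral in \eqref{eq tail} is thus at most
\[
\ep^2\sum_{l\ge2}e^{C\ep(l+1)}\,\frac{\Sigma^{\lfloor l/2\rfloor}}{\lfloor l/2\rfloor!}<\infty .\qedhere
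\]
\end{proof}

\end{document}
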